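\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\Nb}{\mathcal{N}}
\newcommand{\VR}{\operatorname{VR}}
\newcommand{\FR}{\operatorname{FillRad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cupl}{\mathbf{cup}}
\newcommand{\cat}{\mathbf{cat}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{Persistent Cup Powers and the Filling Radius\\ of Complex Projective Spaces}
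\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the persistent cohomology ring of the Vietoris--Rips filtration of $\CP^n$, with the Fubini--Study metric of diameter $\pi$, beyond the first critical scale $\arccos(-1/3)$. The degree-two generator $\xi$ dies at this scale. We show that, over a field of characteristic $p\geq5$, what survives is exactly the subalgebra generated by $\xi^p$. The persistent cup-length therefore drops from $n$ to $\lfloor n/p\rfloor$. As $p$ grows, the lifetime of $\xi^p$ tends to $2\pi/3$, uniformly in $n$.

The same mechanism determines the asymptotic value of Gromov's filling radius of $\CP^n$. Katz proved that the rational filling radius equals $\frac12\arccos(-1/3)$ for every $n$. We prove that the integral filling radius is always smaller than $\pi/3$ and converges to $\pi/3$. Both our upper and our lower bounds depend on $n$ only through the largest prime power dividing it.
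\end{abstract}

\section{Introduction}

\head{Cup products in persistence.}
The cup product refines persistent homology. Contessoto, M\'emoli, Stefanou and Zhou introduced the \emph{persistent cup-length} \cite{CMSZ}, which records the length of the image of each transition map in cohomology. M\'emoli, Stefanou and Zhou then introduced \emph{persistent cup modules} and the \emph{persistent LS-category}, and proved that they are stable \cite{MSZ}. Related invariants arise from Steenrod operations \cite{MMZ} and from topological complexity \cite{MZ}.

\head{Beyond the first critical scale.}
The Vietoris--Rips complex of a closed Riemannian manifold recovers the manifold at small scales \cite{Hau}. The later homotopy types are known for the circle \cite{AA}, but in general they are hard to determine. This is why several examples in \cite{MSZ,MZ} contain regions of undetermined values. Changes in the filtration are related to critical sets of the diameter functional \cite{Katz89,MW}. Already for the $2$-sphere, the diameters of these sets accumulate at $2\pi/3$ \cite{Katz89,KMW}.

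We consider $\CP^n$, whose cohomology ring $\bbZ[\xi]/(\xi^{n+1})$ consists entirely of cup powers. We represent its points by unit vectors in $\bbC^{n+1}$ and use the Fubini--Study distance
\[
d(x,y)=2\arccos|\ip xy| .
\]
The diameter is $\pi$, and every projective line is a unit round sphere $\bbS^2$. The first critical scale is $\zeta_2:=\arccos(-\frac13)$, the diameter of a regular tetrahedron in such a line.

\head{The filling radius.}
The \emph{filling radius} $\FR(M)$ of a closed oriented Riemannian manifold was introduced by Gromov \cite{Gro}. It is half the scale at which the integral fundamental class dies in the Vietoris--Rips filtration \cite{LMO}. We write $\FR(M;K)$ for the version with coefficients in a field $K$.

In 1983 Katz \cite{Katz83} computed the filling radii of spheres and real projective spaces. He also proved that $\FR(M)\leq\frac13\operatorname{diam}(M)$, with equality for real projective spaces, and that $\FR(\CP^n)\geq\zeta_2/2$. In 1991 he showed that $\FR(\CP^n;\bbQ)=\zeta_2/2$ for all $n$ and that $\FR(\CP^2)=\zeta_2/2$, and he found a torsion obstruction to filling $\CP^3$ at that scale \cite{Katz91a}; see also \cite{Katz91b,Katz91c}. To our knowledge, it has remained open where $\FR(\CP^n)$ lies in the interval $[\zeta_2/2,\pi/3]$ for large $n$.

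\subsection*{Our contributions.}

For $n\geq2$, let $q(n)$ be the largest prime power dividing $n$. Only finitely many $n$ have $q(n)$ below a given bound, so $q(n)\to\infty$.

\begin{theorem}[Filling radius]\label{thm:fill}
We have
\[
\lim_{n\to\infty}\FR(\CP^n)=\frac{\pi}{3}.
\]
More precisely:
\begin{enumerate}
\item For every $r<2\pi/3$ there is $Q$ such that $\FR(\CP^n)\geq r/2$ whenever $q(n)\geq Q$. For some $r>\zeta_2$ one can take $Q=3$, which covers all $n\geq3$.
\item For every $n\geq2$, we have $\FR(\CP^n)\leq\dfrac\pi3-\dfrac1{256\,q(n)^2}$.
\end{enumerate}
\end{theorem}

Thus complex projective spaces are asymptotically extremal in Katz's diameter inequality, and their filling radii take infinitely many values.

The source of Thm.~\ref{thm:fill} is a phenomenon in the persistent cohomology ring. For a field $K$, let $R_r\subseteq\bfH^*(\CP^n;K)$ be the subalgebra of classes that extend to $\VR_r(\CP^n)$; see Sec.~\ref{sec:nbhd}. For an odd prime $p$, set
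\[
d_p:=\arccos\left(-\frac{\cos(\pi/p)}{1+\cos(\pi/p)}\right),
\]
so that $\zeta_2=d_3<d_5<d_7<\cdots<2\pi/3$.

\begin{theorem}[Persistent cohomology ring]\label{thm:ring}
Let $K$ have characteristic $p\geq0$.
\begin{enumerate}
\item If $r<\zeta_2$, then $R_r=\bfH^*(\CP^n;K)$.
\item If $p\in\{0,2,3\}$ and $r>\zeta_2$, then $R_r=K$.
\item If $p\geq5$, there is $b_p\in(\zeta_2,d_p]$, independent of $n$, such that
\[
R_r=K[\xi^p]\quad\text{for }\zeta_2<r<b_p,\qquad\qquad R_r=K\quad\text{for }r>d_p .
\]
Here $K[\xi^p]$ is the subalgebra generated by $\xi^p$. Moreover, $b_p\to2\pi/3$ as $p\to\infty$.
\end{enumerate}
In particular, $2\FR(\CP^n;K)$ lies in $[b_p,d_p]$ if $p\geq5$ and $p$ divides $n$, and it equals $\zeta_2$ in all other cases.
\end{theorem}

Item 1 and the case $p=0$ are due to Katz. The main new assertion is that $\xi^p$ survives. It gives the following values of the invariants of \cite{MSZ}.

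\begin{maincor}[Persistent cup-length and LS-category]\label{cor:inv}
Let $K$ have characteristic $p\geq5$, and let $r_0>0$ be sufficiently small. For $r\geq r_0$,
\[
\cupl(\VR_\bullet(\CP^n))([r_0,r])=
\begin{cases}
n,& r<\zeta_2,\\
\lfloor n/p\rfloor,&\zeta_2<r<b_p,\\
0,& r>d_p .
\end{cases}
\]
In the middle range, the persistent $\ell$-cup module has rank one on $[r_0,r]$ in the degrees $2j$ with $p\mid j$ and $\ell p\leq j\leq n$, and rank zero in all other degrees.

The persistent LS-category $\cat(\VR_\bullet(\CP^n))([r_0,r])$ grows linearly in $n$ for every fixed $r<2\pi/3$, and it vanishes for $r>2\pi/3$.
\end{maincor}

\head{The method.}
We do not determine any homotopy type beyond $\zeta_2$. A probability measure on $\CP^n$ has a density matrix. If its support has diameter less than $2\pi/3$, then the top eigenvalue of this matrix has multiplicity at most two. The class $\xi$ is therefore defined away from a locus on which it has two competing extensions $\xi_1,\xi_2$. We prove that $\xi_1-\xi_2$ is nilpotent there, up to torsion, \emph{with bounds independent of $n$}. The identity $\xi_1^p-\xi_2^p=(\xi_1-\xi_2)^p$ in characteristic $p$ then lets $\xi^p$ extend across the locus.

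Several ingredients come from earlier work. The use of nilpotence and Frobenius powers is in the spirit of Quillen \cite{Qui}. The nilpotence bound combines Bargmann's phase of a triangle \cite{Bar} with the spectral form of the regularity lemma \cite{Sze}. The multiplicity bound is a moment inequality of the kind used for systems of lines \cite{DGS}. The upper bounds build on Katz's contraction argument, his families of tetrahedra and his pyramids \cite{Katz83,Katz91a,Katz91c}. Odd trigonometric polynomials were used for thickenings of the circle in \cite{ABF}.

We do not obtain the exact value of $\FR(\CP^n)$ for an individual $n\geq3$. Also, the number $Q$ given by our proof has tower-type growth as $r\to2\pi/3$.

\head{Organization of the paper.}
In Sec.~\ref{sec:prelim} we set up the model of the filtration and the algebra of cup powers. In Sec.~\ref{sec:extend} we show that certain cup powers survive, and in Sec.~\ref{sec:fill} we show that others die. In Sec.~\ref{sec:proofs} we prove Thm.~\ref{thm:fill}, Thm.~\ref{thm:ring} and Cor.~\ref{cor:inv}.

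\section{Persistent cup powers}\label{sec:prelim}

Throughout, $M=\CP^n$.

\subsection{Kuratowski neighborhoods}\label{sec:nbhd}

Let $L^\infty(M)$ be the space of bounded real functions on $M$, with the supremum norm. The map $x\mapsto d_x:=d(x,\cdot)$ embeds $M$ isometrically in $L^\infty(M)$. Set
\[
\Nb_r:=\{f\in L^\infty(M):\|f-d_x\|<r/2\text{ for some }x\in M\}.
\]
Let $\VR_r(M)$ be the complex of finite subsets of diameter less than $r$. Lim, M\'emoli and Okutan proved that there are homotopy equivalences $\VR_r(M)\simeq\Nb_r$ commuting up to homotopy with the inclusions \cite{LMO}. We work with $\Nb_r$. By definition, $2\FR(M)$ is the infimum of the $r$ for which $[M]$ vanishes in $\bfH_{2n}(\Nb_r;\bbZ)$.

Let $G$ be an abelian group and $\alpha\in G$. For an integral cohomology class $y$, we write $\alpha y$ for its image under the coefficient map $\bbZ\to G$, $1\mapsto\alpha$.

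\begin{definition}
The class $\alpha\xi^j\in\bfH^{2j}(M;G)$ \textbf{survives to scale $r$} if it is the restriction of a class in $\bfH^{2j}(\Nb_r;G)$. For $G=K$, the surviving classes span the graded subalgebra $R_r$.
\end{definition}\begin{lemma}\label{lem:QZ}
The class $[M]$ is nonzero in $\bfH_{2n}(\Nb_r;\bbZ)$ if and only if $\frac1p\xi^n\in\bfH^{2n}(M;\bbQ/\bbZ)$ survives to scale $r$ for some prime $p$.
\end{lemma}

\begin{proof}
We have $\bfH^*(-;\bbQ/\bbZ)=\operatorname{Hom}(\bfH_*(-;\bbZ),\bbQ/\bbZ)$. Homomorphisms to $\bbQ/\bbZ$ detect nonzero elements, and every nonzero element of $\bbQ/\bbZ$ has a multiple of the form $1/p$.
\end{proof}

\subsection{Cup powers in a projective bundle}

Let $E$ be a complex vector bundle of rank two. Let $c_1,c_2$ be the Chern classes of $E^*$, and let $\xi_1,\xi_2$ be its Chern roots. Set
\[
t:=\xi_1-\xi_2,\qquad \Delta:=t^2=c_1^2-4c_2,\qquad h_{j-1}:=\frac{\xi_1^j-\xi_2^j}{\xi_1-\xi_2}\in\bbZ[c_1,c_2].
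\]
If $L\subset E$ is a line subbundle and $\xi=c_1(L^*)$, then $\xi^2=c_1\xi-c_2$. By induction,
\begin{equation}\label{eq:power}
\xi^j=h_{j-1}\,\xi-c_2\,h_{j-2}\qquad(j\geq1).
\end{equation}
If $q$ is a power of a prime $p$ and $q\mid j$, then $\xi_1^j-\xi_2^j\equiv(\xi_1^{j/q}-\xi_2^{j/q})^q$ modulo $p$. Hence
\begin{equation}\label{eq:frob}
h_{j-1}\equiv t^{\,q-1}\,(h_{j/q-1})^q\pmod p .
\end{equation}
Since $t\equiv c_1$ modulo $2$, it follows for every prime $p$ that
\begin{equation}\label{eq:ideal}
h_{j-1}\in\big(p,\ \Delta^{\lfloor(q-1)/2\rfloor}\big)\subseteq\bbZ[c_1,c_2].
\end{equation}

\section{Extending cup powers}\label{sec:extend}

In Sec.~\ref{sec:density} we attach a density matrix to each point of $\Nb_r$. In Sec.~\ref{sec:glue} we reduce the survival of cup powers to the nilpotence of $\Delta$. We prove this nilpotence near $\zeta_2$ in Sec.~\ref{sec:near}, and at every scale below $2\pi/3$ in Sec.~\ref{sec:all}.

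\subsection{Density matrices}\label{sec:density}

An \textbf{$s$-measure} is a Borel probability measure $\mu$ on $M$ such that $|\ip xy|\geq s$ for all $x,y$ in its support. Its \textbf{density matrix} is $\rho:=\int xx^*\,d\mu(x)$. This is a positive semidefinite operator of trace one. We denote its eigenvalues by $\lambda_1\geq\lambda_2\geq\cdots$, with $\lambda_i=0$ for $i>n+1$.

Write $c:=|\ip xy|^2$, and let $\mathbb E$ denote expectation for independent $x,y$ with law $\mu$. Then $a:=\tr\rho^2=\mathbb E\,c$ satisfies
\begin{equation}\label{eq:top}
s^2\leq a\leq\lambda_1 .
\end{equation}

\begin{lemma}\label{lem:mult}
Every $s$-measure satisfies
\begin{equation}\label{eq:moment}
0\leq\mathbb E\,(1-c)(c-s^2)\leq(1+s^2)a-s^2-\frac{2a^3}{a+\lambda_1^2}.
\end{equation}
If $\lambda_1=\dots=\lambda_k$ for some $k\geq2$, then $s^2\leq1/(k+1)$.
\end{lemma}

\begin{proof}
On $\operatorname{Sym}^2\bbC^{n+1}$, consider the operators $T=\int(x\otimes x)(x\otimes x)^*d\mu$ and $S=\rho\otimes\rho$. Then $\tr T^2=\mathbb E\,c^2$, and
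\[
\tr(TS)=\int\ip{\rho x}{x}^2d\mu\geq a^2,\qquad \tr S^2=\tfrac12(a^2+\tr\rho^4)\leq\tfrac12a(a+\lambda_1^2).
\]
The Cauchy--Schwarz inequality gives $\mathbb E\,c^2\geq2a^3/(a+\lambda_1^2)$, which proves Eqn.~\eqref{eq:moment}.

If $\lambda_1=\dots=\lambda_k$, then $\lambda_1^2\leq a/k$ and $a\leq\lambda_1\leq1/k$. The right-hand side of Eqn.~\eqref{eq:moment} is therefore at most
\begin{equation}\label{eq:factor}
(1+s^2)a-s^2-\frac{2k\,a^2}{k+1}=-\frac{(1-ka)(1-2a)}{k+1}-\Big(s^2-\frac1{k+1}\Big)(1-a).
\end{equation}
The first term is nonpositive, so $s^2\leq1/(k+1)$.
\end{proof}

Now fix $r<2\pi/3$, and set $s:=\cos(r/2)>\frac12$. For $f\in\Nb_r$, let $\mu_f$ be the probability measure proportional to
\[
\big(r/2-\|f-d_x\|\big)_+\,d\mathrm{vol}(x).
\]
It depends continuously on $f$ in total variation. Its support has diameter at most $r$, so it is an $s$-measure. The eigenvalues $\lambda_i$ thus become continuous functions on $\Nb_r$.

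On the open set $U_1:=\{\lambda_1>\lambda_2\}$, the top eigenline defines a line bundle $L$. If $f=d_x$, then $\mu_f$ is invariant under the stabilizer of $x$, so $x$ is an eigenvector. Its eigenvalue is at least $\cos^2(r/4)>\frac12$. Hence $M\subset U_1$, and $L|_M$ is the tautological bundle. We continue to write $\xi$ for $c_1(L^*)$.

Lem.~\ref{lem:mult} with $k=2$ and $k=3$ gives the following.

\begin{proposition}\label{prop:retract}
If $r<\zeta_2$, then $U_1=\Nb_r$, and the top eigenline defines a retraction $\Nb_r\to M$. If $r<2\pi/3$, then $\lambda_1>\lambda_3$ on all of $\Nb_r$.
\end{proposition}

\subsection{Gluing across a double eigenvalue}\label{sec:glue}

Wherever $\lambda_2>\lambda_3$, the top two eigenvalues define a rank-two spectral bundle $E$.

\begin{definition}
Let $A,k$ be positive integers. The scale $r<2\pi/3$ is \textbf{$(A,k)$-nilpotent} if, for every $n$, there is an open set $U_2\subseteq\Nb_r$ such that $U_1\cup U_2=\Nb_r$, the inequality $\lambda_2>\lambda_3$ holds on $U_2$, and
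\[
A\cdot\Delta(E)^k=0\quad\text{in }\bfH^{4k}(U_2;\bbZ).
\]
\end{definition}

\begin{proposition}\label{prop:glue}
Let $r$ be $(A,k)$-nilpotent, and let $p$ be a prime.
\begin{enumerate}
\item If $p\nmid A$ and $p\geq2k+1$, then $\xi^p$ survives to scale $r$ over every field of characteristic $p$.
\item If a power $q\geq2k+1$ of $p$ divides $j$, then $\frac1p\xi^j$ survives to scale $r$ with coefficients in $\bbQ/\bbZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the first case, take $q=j=p$ and $\alpha=1\in K$. In the second, take $\alpha=1/p\in\bbQ/\bbZ$. In both cases $p\alpha=0$.

We claim that $\alpha\Delta^k=0$ on $U_2$. In the first case this holds because $A$ is invertible in $K$. In the second, the coefficient map $1\mapsto1/p$ factors through $\bbQ$, where the torsion class $\Delta^k$ vanishes. By Eqn.~\eqref{eq:ideal}, it follows that $\alpha h_{j-1}=0$ on $U_2$.

On $U_1\cap U_2$ we have $L\subset E$. By Eqn.~\eqref{eq:power}, the class $\alpha\xi^j$ on $U_1$ and the class $-\alpha c_2h_{j-2}$ on $U_2$ agree on the intersection. By the Mayer--Vietoris sequence they come from a class on $\Nb_r$. This class restricts to $\alpha\xi^j$ on $M\subset U_1$.
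\end{proof}

\subsection{Nilpotence near the first critical scale}\label{sec:near}

\begin{proposition}\label{prop:near}
Some scale $r>\zeta_2$ is $(12,1)$-nilpotent.
\end{proposition}

\begin{proof}
For a Hermitian plane $E$, let $W(E)$ be the oriented Euclidean $3$-space of traceless Hermitian operators on $E$. Given a measure with $\lambda_2>\lambda_3$, let $P$ be the projection onto its top plane $E$. Let $\beta(x)\in W(E)$ be the traceless part of $(Px)(Px)^*$, and set
\[
\tau(\mu):=\int\beta(x)^{\otimes3}d\mu(x)\in\operatorname{Sym}^3W(E).
\]
For the uniform measure on a regular tetrahedron in $\mathbb P(E)=\bbS^2$, this tensor is a nonzero multiple of the cubic form $X_1X_2X_3$ in suitable coordinates. The stabilizer of that form in $SO(3)$ is the alternating group $A_4$. Fix an invariant neighborhood $\mathcal O$ of the orbit of this tensor, with an equivariant retraction $\mathcal O\to SO(3)/A_4$.

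We claim that there is $\epsilon>0$, independent of $n$, with the following property. Every $s$-measure with $s=\cos((\zeta_2+\epsilon)/2)$ and $\lambda_1-\lambda_2<\epsilon$ satisfies $\lambda_2>\lambda_3$ and $\tau(\mu)\in\mathcal O$.

Otherwise, take counterexamples with $\epsilon\to0$, so that $s^2\to\frac13$. Pass to a subsequence along which $a$ and $\lambda_1$ converge. Their limits satisfy $2\lambda_1^2\leq a\leq\lambda_1\leq\frac12$. Eqns.~\eqref{eq:moment} and \eqref{eq:factor} with $k=2$ then force
\[
a\to\tfrac12,\qquad\lambda_1,\lambda_2\to\tfrac12,\qquad\mathbb E\,\big|(1-c)(c-\tfrac13)\big|\to0 .
\]
In particular $\lambda_2>\lambda_3$ eventually, and $\int\|x-Px\|^2d\mu\to0$.

Identify the top planes with $\bbC^2$. Along a further subsequence, the laws of $(Px)(Px)^*$ converge to a measure on the rank-one projections, that is, on $\bbS^2$. This measure has barycenter zero. Any two distinct points in its support have $c=\frac13$, so they have inner product $-\frac13$ as unit vectors in $\mathbb R^3$. At most three such vectors are linearly independent, and four of them form a regular tetrahedron. The limit is therefore the uniform measure on a regular tetrahedron. Hence $\tau(\mu)\in\mathcal O$ eventually, a contradiction.

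Take $r=\zeta_2+\epsilon<2\pi/3$ and $U_2=\{\lambda_1-\lambda_2<\epsilon\}$. On $U_2$, the section $\tau(\mu_f)$ reduces the structure group of $W(E)$ to $A_4$. So $W(E)$ is trivial on a $12$-sheeted cover. Its first Pontryagin class is $\Delta(E)$, and the transfer gives $12\,\Delta(E)=0$.
\end{proof}

\subsection{Nilpotence at every scale below $2\pi/3$}\label{sec:all}

Fix $s>\frac12$. Choose $\frac12<\sigma<\sigma'<s$, and set $\kappa:=\sigma'^2-\sigma^2$. All constants in this subsection depend only on these choices.

\begin{lemma}[Phase of a triangle]\label{lem:phase}
Let $u,v,w$ be unit vectors whose pairwise inner products have modulus at least $\sigma$. Then $\ip uv\ip vw\ip wu$ has an argument
\[
\varphi(u,v,w)\in(-\pi,\pi),
\]
which depends only on the three lines. There is $\delta>0$ such that the phases of two such triples differ by less than $\pi/4$ whenever corresponding inner products differ by at most $\delta$.
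\end{lemma}

\begin{proof}
Suppose the product is a negative real number. After multiplying the vectors by unit scalars, we may assume that all three inner products are negative reals. Then $\|u+v+w\|^2\leq3-6\sigma<0$, which is impossible. The last assertion follows from uniform continuity, since the admissible $3\times3$ Gram matrices form a compact set.
\end{proof}

Let $\mu$ be an $s$-measure, and let $e_1,e_2$ be unit vectors with $\ip{\rho e_i}{e_i}\geq\sigma'^2$. The measure $(|\ip x{e_i}|^2-\sigma^2)_+\,d\mu(x)$ has mass at least $\kappa$. Let $\mu_i$ be its normalization. Then
\begin{equation}\label{eq:dominate}
\mu_i\leq\kappa^{-1}\mu,\qquad|\ip x{e_i}|\geq\sigma\ \text{ on the support of }\mu_i .
\end{equation}
Set $\nu:=\mu_1\otimes\mu_2$. For $z=(x,y)$ and $z'=(x',y')$ in the support of $\nu$, define
\begin{align*}
\omega(z)&:=\frac{\ip{e_1}x\ip xy\ip y{e_2}}{|\ip{e_1}x\ip xy\ip y{e_2}|},\\
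\Theta(z,z')&:=\varphi(e_1,x,x')+\varphi(x',x,y)+\varphi(x',y,y')+\varphi(y',y,e_2).
\end{align*}
The four triangles fill the hexagon $e_1,x,y,e_2,y',x'$. Each interior edge contributes a positive factor to the product of their inner products, so
\begin{equation}\label{eq:lift}
e^{i\Theta(z,z')}=\omega(z)/\omega(z'),\qquad|\Theta(z,z')|<4\pi .
\end{equation}
Finally, set
\[
\psi(z):=\omega(z)\exp\Big(-i\int\Theta(z,z')\,d\nu(z')\Big),\qquad m_j(\mu,e_1,e_2):=\int\psi(z)^j\,d\nu(z).
\]

The function $\psi$ is locally constant in $z$. The next proposition shows that, for this reason, its values cannot be too evenly distributed on the circle.

\begin{proposition}\label{prop:moments}
There is $J$, independent of $n$, $\mu$, $e_1$ and $e_2$, such that $m_j(\mu,e_1,e_2)\neq0$ for some $1\leq j\leq J$.
\end{proposition}

\begin{proof}
Choose unit representatives of the points of $M$ measurably.

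\head{Step 1: choice of constants.}
For an integer $D\geq1$, partition the product of the closed unit balls in $\bbC^D$, $\bbC^D$, $\bbC$, $\bbC$, $\bbC$ into finitely many Borel cells of diameter at most $\delta/3$. Let $C(D)$ be the number of cells. Fix an integer $T\geq144/(\kappa\delta^2)$ and integers $1=D_0<D_1<\dots<D_T$ with
\[
D_{i+1}\geq\frac{4000\,\pi\,C(D_i)}{\kappa\delta^2}.
\]
Set $J:=4\max_iC(D_i)$.

\head{Step 2: a cell of definite mass.}
Since $\tr\rho=1$, some consecutive pair $D=D_i$, $D'=D_{i+1}$ satisfies $\sum_{D<l\leq D'}\lambda_l\leq1/T$. Write each vector as
\[
x=x^{\mathrm{low}}+x^{\mathrm{mid}}+x^{\mathrm{high}},
\]
using an eigenbasis of $\rho$ and the index ranges $l\leq D$, $D<l\leq D'$ and $l>D'$. By Eqn.~\eqref{eq:dominate} and Chebyshev's inequality, the set of $z=(x,y)$ for which $\|x^{\mathrm{mid}}\|$ or $\|y^{\mathrm{mid}}\|$ exceeds $\delta/6$ has $\nu$-measure at most $72/(\kappa\delta^2T)\leq\frac12$.

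Partition the remaining pairs in the support of $\nu$ according to the cell containing
\[
\big(x^{\mathrm{low}},\ y^{\mathrm{low}},\ \ip{e_1}x,\ \ip xy,\ \ip y{e_2}\big).
\]
One part, which we call $Z$, satisfies $\nu(Z)\geq1/(2C(D))$.

\head{Step 3: $\psi$ is nearly constant on $Z$.}
Let $z_1=(x_1,y_1)$ and $z_2=(x_2,y_2)$ lie in $Z$. Call $z'=(x',y')$ \emph{good} if the three numbers
\[
\ip{x_1-x_2}{x'},\qquad\ip{y_1-y_2}{x'},\qquad\ip{y_1-y_2}{y'}
\]
have modulus at most $\delta$. The low and middle parts each contribute at most $\delta/3$ to any of these numbers. The high part $v$ of $x_1-x_2$, or of $y_1-y_2$, satisfies
\[
\int|\ip v{x'}|^2d\mu(x')=\ip{\rho v}v\leq4\lambda_{D'+1}\leq4/D'.
\]
So the $z'$ that are not good have $\nu$-measure at most $108/(\kappa\delta^2D')$.

Let $\theta\in(-\pi,\pi]$ be the argument of $\omega(z_1)/\omega(z_2)$. By Eqn.~\eqref{eq:lift},
\[
\Theta(z_1,z')-\Theta(z_2,z')\equiv\theta\pmod{2\pi}.
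\]
If $z'$ is good, corresponding inner products in $\Theta(z_1,z')$ and $\Theta(z_2,z')$ differ by at most $\delta$. By Lem.~\ref{lem:phase}, the left-hand side then lies in $(-\pi,\pi)$, so it \emph{equals} $\theta$. For all other $z'$ it differs from $\theta$ by at most $9\pi$. Integrating over $z'$ gives
\[
\big|\arg\big(\psi(z_1)/\psi(z_2)\big)\big|\leq\frac{972\,\pi}{\kappa\delta^2D'}\leq\frac1{4C(D)} .
\]

\head{Step 4: a nonzero moment.}
Let $J':=4C(D)\leq J$. The Fej\'er kernel
\[
F(\theta)=\sum_{|j|\leq J'}\Big(1-\frac{|j|}{J'+1}\Big)e^{ij\theta}
\]
is nonnegative, and it is at least $(J'+1)/2$ for $|\theta|\leq1/J'$. Fix $z_2\in Z$. If $m_1=\dots=m_{J'}=0$, then
\[
1=\int F\big(\arg(\psi(z)/\psi(z_2))\big)\,d\nu(z)\geq\nu(Z)\,\frac{J'+1}2>1,
\]
a contradiction.
\end{proof}

\begin{proposition}\label{prop:all}
Every scale $r<2\pi/3$ is $(J!,J)$-nilpotent for some $J=J(r)$.
\end{proposition}

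\begin{proof}
Take $s=\cos(r/2)$ and $U_2:=\{\lambda_2>\lambda_3,\ \lambda_2>\sigma'^2\}$. By Eqn.~\eqref{eq:top} and Prop.~\ref{prop:retract}, we have $U_1\cup U_2=\Nb_r$.

On the projective bundle $\mathbb P(E)\to U_2$, the bundle $E$ splits orthogonally as $L_1\oplus L_2$, with $L_1$ tautological. Unit vectors $e_i\in L_i$ satisfy $\ip{\rho e_i}{e_i}\geq\lambda_2>\sigma'^2$, so $m_j(\mu_f,e_1,e_2)$ is defined.

This number depends continuously on $(f,e_1,e_2)$. Indeed, extend the functions $\arg w$ and $w/|w|$ continuously to $\bbC$ from the compact sets on which they are used. All the integrands then become continuous, and the normalizing masses are at least $\kappa$.

Multiplying $e_1,e_2$ by unit scalars $u_1,u_2$ leaves $\nu$ and $\Theta$ unchanged and multiplies $\omega$ by $u_1\bar u_2$. Thus $m_j$ is a section of $(L_1^*\otimes L_2)^{\otimes j}$, whose first Chern class is $jt$. By Prop.~\ref{prop:moments}, $(m_1,\dots,m_J)$ is a nowhere vanishing section of the direct sum of these bundles. The Euler class $J!\,t^J$ of the sum is therefore zero. Since $\bfH^*(U_2;\bbZ)\to\bfH^*(\mathbb P(E);\bbZ)$ is injective, $J!\,\Delta^J=0$ on $U_2$.
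\end{proof}

\section{Filling cup powers}\label{sec:fill}

We now contract projective lines inside $\Nb_r$, continuously in families. This gives a necessary condition for survival, again in terms of the classes $h_{j-1}$.

\subsection{Contracting families of lines}

The following contraction is the one behind Katz's diameter bound \cite{Katz83}.

\begin{lemma}\label{lem:contract}
Let $g\in L^\infty(M)$ and $x,y\in M$ satisfy $\|g-d_y\|\leq d/2$ and $d(x,y)\leq d$. Then, for every $r>d$, the path
\[
f_u:=\max\big\{d_x-u,\ \min\{g,\ d_x+u\}\big\}\qquad(u\geq0)
\]
lies in $\Nb_r$. It starts at $d_x$ and equals $g$ for $u\geq3d/2$.
\end{lemma}

\begin{proof}
For $u\leq d/2$ we have $\|f_u-d_x\|\leq d/2$. For $u\geq d/2$ we have
\[
d_y-d/2\leq\min\{g,d_x+u\}\leq f_u\leq\max\{g,d_x-u\}\leq d_y+d/2 .
\]
The last assertion holds because $\|g-d_x\|\leq3d/2$.
\end{proof}

Call a subset \textbf{$d$-spread} in a metric space if it has diameter at most $d$ and every point of the space is within distance $d$ of it. A closed ball $Y$ of radius $\pi/3$ is $2\pi/3$-spread in $M$. Applying Lem.~\ref{lem:contract} to $g=d(\cdot,Y)+\pi/3$ shows that
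\begin{equation}\label{eq:null}
M\hookrightarrow\Nb_r\ \text{ is null-homotopic for }r>2\pi/3 .
\end{equation}

For a closed subgroup $\Gamma\subseteq U(2)$ and a $\Gamma$-space $F$, the standard representation of $\Gamma$ defines classes $h_{j-1}$ in the equivariant cohomology $\bfH^*_\Gamma(F)$.

\begin{proposition}\label{prop:fill}
Let $F$ be a compact $\Gamma$-manifold. Let $\mathcal Y\subset F\times\bbS^2$ be a closed invariant set whose fibers over $F$ are $d$-spread in $\bbS^2=\mathbb P(\bbC^2)$. If $r>d$, $1\leq j\leq n$, and $\alpha\xi^j$ survives to scale $r$, then
\[
\alpha h_{j-1}=0\quad\text{in }\bfH_\Gamma^{2j-2}(F;G).
\]
\end{proposition}

\begin{proof}
Choose $d<d'<r$. By compactness, $\mathcal Y$ has an invariant open neighborhood whose fibers have diameter at most $d'$. Choose an invariant continuous function $w:F\times\bbS^2\to[0,1]$ that is $0$ on $\mathcal Y$ and $1$ outside this neighborhood.

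Let $V$ be the Stiefel manifold of linear isometric embeddings $v:\bbC^2\to\bbC^{n+1}$, and let $B:=V\times_\Gamma F$. For $b=[v,e]\in B$, define $g_b\in L^\infty(M)$ by
\[
g_b(z):=\frac{d'}2+\min_{y\in\bbS^2}\big(d(z,vy)+\pi\,w(e,y)\big).
\]
This depends continuously on $b$. If $(e,y_0)\in\mathcal Y$, then the minimum lies between $d(z,vy_0)-d'$ and $d(z,vy_0)$. Hence $\|g_b-d_{vy_0}\|\leq d'/2$.

Let $E\to B$ be the tautological plane bundle. Every point of the line $v(\bbS^2)$ is within $d'$ of such a point $vy_0$. The path in Lem.~\ref{lem:contract} does not depend on $y_0$. It therefore gives a homotopy from the composite $\mathbb P(E)\to M\to\Nb_r$ to a map that factors through $B$.

Consequently, the pullback of $\alpha\xi^j$ to $\mathbb P(E)$ comes from $B$. By the Leray--Hirsch theorem and Eqn.~\eqref{eq:power}, we get $\alpha h_{j-1}=0$ in $\bfH^{2j-2}(B;G)$. Since $V$ is $(2n-2)$-connected and $\Gamma$ acts freely on it, this group is $\bfH_\Gamma^{2j-2}(F;G)$.
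\end{proof}

\subsection{Pyramids}

For $0<\eta\leq\pi/3$, define $d(\eta)\in(\pi/2,2\pi/3)$ by
\[
\cos d(\eta)=-\frac{\cos\eta}{1+\cos\eta}.
\]
This is the side of the equilateral spherical triangle with angle $\pi-\eta$. Note that $d(\pi/p)=d_p$, and that
\begin{equation}\label{eq:deficit}
\tfrac{2\pi}3-d(\eta)\geq\cos d(\eta)+\tfrac12=\tfrac12\tan^2(\eta/2)\geq\eta^2/8 .
\end{equation}

\begin{lemma}\label{lem:pyramid}
Let $\Lambda$ be a closed $(\pi-\eta)$-spread subset of the circle of longitudes. Let $Y\subset\bbS^2$ consist of the north pole and the points of colatitude $d=d(\eta)$ with longitude in $\Lambda$. Then $Y$ is $d$-spread in $\bbS^2$.
\end{lemma}

\begin{proof}
The law of cosines gives $\operatorname{diam}Y\leq d$. Points of colatitude at most $d$ are within $d$ of the pole.

Consider a point of colatitude $\vartheta\in[d,\pi]$. Choose a point of $Y$ of colatitude $d$ whose longitude differs from it by $\gamma\leq\pi-\eta$. The cosine of their distance is
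\[
\cos\vartheta\cos d+\sin\vartheta\sin d\cos\gamma .
\]
If $\cos\gamma\geq0$, this is nonnegative. If $\cos\gamma<0$, it is nondecreasing in $\vartheta$ on $[d,\pi]$, and it is at least $\cos d$ at $\vartheta=d$. In both cases the distance is at most $d$.
\end{proof}

\begin{proposition}\label{prop:die}
Let $K$ have characteristic $p$, and let $1\leq j\leq n$. Then $\xi^j\notin R_r$ in each of the following cases:
\begin{enumerate}
\item $j\neq0$ in $K$ and $r>\zeta_2$;
\item $p=2$ and $r>\zeta_2$;
\item $p$ is an odd prime and $r>d_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Prop.~\ref{prop:fill} with $F$ a point. By Lem.~\ref{lem:pyramid}, the pyramid over a regular $p$-gon is $d_p$-spread for odd $p$. For $p=3$ it is a regular tetrahedron.

In case 1, use the tetrahedron and let $\Gamma$ be the center of $U(2)$. Then $\xi_1=\xi_2$ generates $\bfH^*(B\Gamma;K)$, and $h_{j-1}=j\,\xi_1^{j-1}\neq0$.

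In cases 2 and 3, let $\Gamma$ be generated by $\operatorname{diag}(1,e^{2\pi i/p})$. For odd $p$ it preserves the pyramid. For $p=2$ it preserves a tetrahedron whose opposite edge midpoints lie on the rotation axis. Now $\xi_1=0$, and $h_{j-1}=\xi_2^{j-1}\neq0$ in $\bfH^*(B(\bbZ/p);K)$.
\end{proof}

For integral coefficients we need a positive-dimensional family of pyramids.

\begin{proposition}\label{prop:integral}
Let $n\geq2$ and $k=q(n)$. Then $[M]=0$ in $\bfH_{2n}(\Nb_r;\bbZ)$ for $r>d(\frac1{4k})$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the diagonal torus of $U(2)$, which rotates $\bbS^2$ about the poles. Let $F$ be the set of trigonometric polynomials
\[
g(\theta)=\operatorname{Re}\sum_{l=1}^kz_le^{i(2l-1)\theta},\qquad\|g\|_\infty=1,
\]
with $\Gamma$ acting by rotation of $\theta$. Radial projection identifies $F$ with the unit sphere in a representation with weights $t,3t,\dots,(2k-1)t$, up to sign.

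For $g\in F$, set $\Lambda_g:=\{g\geq\frac12\}$. We have $g(\theta+\pi)=-g(\theta)$, and Bernstein's inequality gives $|g'|<2k$. So $\Lambda_g$ has diameter at most $\pi-\frac1{2k}$, and it contains an arc of radius $\frac1{4k}$. It is therefore $(\pi-\frac1{4k})$-spread. Lem.~\ref{lem:pyramid} turns these sets into a closed invariant family $\mathcal Y$ with $d(\frac1{4k})$-spread fibers.

By Lem.~\ref{lem:QZ} and Prop.~\ref{prop:fill}, it suffices to show that $\frac1ph_{n-1}\neq0$ in $\bfH^*_\Gamma(F;\bbQ/\bbZ)$ for every prime $p$. The Gysin sequence gives
\[
\bfH_\Gamma^*(F;\bbZ)=\bbZ[\xi_1,\xi_2]\big/\big(1\cdot3\cdots(2k-1)\,t^k\big).
\]
This ring surjects onto the free abelian group $\bbZ[\xi_1,t]/(t^k)$.

Let $q\geq1$ be the largest power of $p$ dividing $n$. Then $q\leq k$. Modulo $t$ we have $h_{n/q-1}\equiv(n/q)\,\xi_1^{n/q-1}$, which is nonzero modulo $p$. By Eqn.~\eqref{eq:frob}, $h_{n-1}$ is nonzero modulo $(p,t^k)$. Hence some homomorphism $\bfH_\Gamma^{2n-2}(F;\bbZ)\to\bbZ$ takes a value prime to $p$ on $h_{n-1}$. By the universal coefficient theorem, this homomorphism is evaluation on an integral homology class. The class $\frac1ph_{n-1}$ is nonzero on that homology class.
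\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Thm.~\ref{thm:fill}]
Let $r<2\pi/3$. By Prop.~\ref{prop:all}, the scale $r$ is $(J!,J)$-nilpotent, with $J$ independent of $n$. Suppose $q(n)\geq2J+1$, and let $p$ be the prime dividing $q(n)$. By Prop.~\ref{prop:glue}(2), the class $\frac1p\xi^n$ survives to scale $r$. Lem.~\ref{lem:QZ} gives $\FR(\CP^n)\geq r/2$.

Using Prop.~\ref{prop:near} in place of Prop.~\ref{prop:all}, we get the same conclusion for some $r>\zeta_2$ whenever $q(n)\geq3$. This proves item 1.

Item 2 follows from Prop.~\ref{prop:integral} and Eqn.~\eqref{eq:deficit}. The two items give the limit, since $q(n)\to\infty$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:ring}]
Item 1 follows from Prop.~\ref{prop:retract}. Item 2 follows from Prop.~\ref{prop:die}, since $d_3=\zeta_2$.

Let $p\geq5$. Define $b_p$ as the supremum of the $r<2\pi/3$ such that $\xi^p$ survives to scale $r$ over $\mathbb F_p$ for every $n$. By Prop.~\ref{prop:near} and Prop.~\ref{prop:glue}(1), we have $b_p>\zeta_2$. For any $r<2\pi/3$, Prop.~\ref{prop:all} and Prop.~\ref{prop:glue}(1) give $b_p\geq r$ for all $p\geq2J(r)+1$. Thus $b_p\to2\pi/3$.

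For $r<b_p$, the subalgebra $R_r$ contains $K[\xi^p]$. For $r>\zeta_2$, it is contained in $K[\xi^p]$ by Prop.~\ref{prop:die}(1). For $r>d_p$, it equals $K$ by Prop.~\ref{prop:die}(3). Taking $n=p$, this also shows $b_p\leq d_p$.

The final assertion holds because $[M]$ is nonzero in $\bfH_{2n}(\Nb_r;K)$ exactly when $\xi^n\in R_r$.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:inv}]
For small $r_0$, Hausmann's theorem \cite{Hau} gives $\Nb_{r_0}\simeq M$. The inclusion $M\hookrightarrow\Nb_{r_0}$ has a retraction by Prop.~\ref{prop:retract}. It is therefore a homology isomorphism of simply connected spaces, and hence a homotopy equivalence.

It follows that the persistent cup-length on $[r_0,r]$ is the length of $R_r$. Likewise, the image of the transition map of the $\ell$-cup module is $(R_r^+)^\ell$, where $R_r^+$ is the positive-degree part. Both can be read off from Thm.~\ref{thm:ring}.

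The persistent LS-category on $[r_0,r]$ is the category of the map $M\to\Nb_r$. It is at most $\cat(M)=n$, and it is at least the persistent cup-length over any field \cite{MSZ}. Given $r<2\pi/3$, choose $p$ with $b_p>r$. This gives the lower bound $\lfloor n/p\rfloor$. For $r>2\pi/3$, use Eqn.~\eqref{eq:null}.
\end{proof}

\begin{remark}[Projective manifolds]
The constants in Sec.~\ref{sec:extend} do not depend on the ambient dimension, so the lower bounds pass to submanifolds. Let $X\subset\CP^N$ be a compact connected complex submanifold of complex dimension $n$, with the induced Riemannian metric. Suppose that a power $q\geq2J(r)+1$ of $p$ divides $n$, and that $p\nmid\deg X$. The inclusion is $1$-Lipschitz, and $\frac1p\xi^n$ is nonzero on $[X]$. Prop.~\ref{prop:glue}(2) therefore gives $\FR(X)\geq r/2$.
\end{remark}

\section{Discussion}

\head{Exact lifetimes.}
We proved that $\zeta_2<b_p\leq d_p$. Equality $b_p=d_p$ would determine the filling radius of $\CP^n$ over every field. The first case asks whether $\xi^5$ survives modulo $5$ up to $\arccos(-1/\sqrt5)$, the diameter of the pentagonal pyramid.

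\head{The rate of convergence.}
Thm.~\ref{thm:fill} shows that $\pi/3-\FR(\CP^n)$ is at least a constant multiple of $q(n)^{-2}$. We do not know whether this is the correct order. The only large loss in our lower bound occurs in Prop.~\ref{prop:moments}. A bound $J=O\big((2\pi/3-r)^{-1/2}\big)$ there would give a matching estimate.

\head{The choice of coefficients.}
Over $\bbQ$, $\mathbb F_2$ and $\mathbb F_3$, every positive-degree class of $\CP^n$ dies at $\zeta_2$. Yet the persistent LS-category remains linear in $n$ at every scale below $2\pi/3$. This happens although the integral cohomology of $\CP^n$ has no torsion. Thus persistent cup products over fields of large characteristic can carry information that is absent over the fields most often used in computations.

\end{document}
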